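\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\def\H{\mathbb H}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title{Symplectic squeezing in Hilbert space\\ with bounded derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. We show that every ball in Hilbert space can be mapped into every smaller ball by a Hamiltonian diffeomorphism with bounded support and bounded derivatives of all orders. This answers a question of Abbondandolo in the negative, and shows that regularity in Hilbert scales cannot be omitted from the non-squeezing theorem of Sukhov and Tumanov. The proof is based on a Lagrangian embedding with bounded geometry. For maps with uniformly continuous derivative, we identify the regularity in question with weak continuity.
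\bigskip

\tableofcontents

\section{Introduction}

Let $\B$ be the open unit ball in $\C^n$ and let $\Sigma_R=\{|Z_1|<R\}$. By a theorem of Gromov \cite{Gr}, the ball $r\B$ embeds symplectically in the cylinder $\Sigma_R$ only if $r\le R$. Hamiltonian PDEs raise the same problem in a Hilbert space $\H$. Kuksin \cite{Ku} proved non-squeezing for compact perturbations of linear flows. Particular equations were treated by Bourgain \cite{Bo}, by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and by Killip, Visan and Zhang \cite{KVZ}, among others. Abbondandolo and Majer \cite{AM2} proved non-squeezing for maps with bounded derivatives when the image of the ball is convex. Sukhov and Tumanov \cite{ST} proved it when the tangent maps and their inverses are uniformly bounded in the spaces $\H_s$, $0\le s\le s_0$, of a Hilbert scale, for some $s_0>0$.

Recently Abbondandolo \cite{Ab} showed that some hypothesis is needed: he constructed a smooth symplectomorphism of $\H$ taking a large ball into a thin cylinder. His map is not uniformly continuous on the ball, so its differential is unbounded there, in contrast with the usual flows of PDEs. He asked whether non-squeezing holds for symplectomorphisms all of whose derivatives are bounded on bounded sets. An affirmative answer, or the validity of the theorem of \cite{ST} for $s_0=0$, would be the natural general form of Gromov's theorem.

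We prove that both statements are false. A Hamiltonian diffeomorphism with bounded support and globally bounded derivatives of all orders can take $r\B$ into an arbitrarily small {\it ball}. Moreover, the whole slab $\{\|\Im Z\|<1\}$ embeds symplectically in $\B$ with bounded derivatives. As a consequence, the least Lipschitz constant needed to embed $r\B$ in $R\B$ or in $\Sigma_R$ is $r/R$ up to an absolute factor.

The slab is a neighborhood of a Lagrangian subspace, so the task is to fold this subspace into a bounded set while keeping a tubular neighborhood of fixed width. We first show that a real Hilbert space $X$ is diffeomorphic, with bounded derivatives, to $S\times X$, where $S$ is its unit sphere. We then immerse $S$ as a Whitney sphere, and remove the double point with the help of one extra real variable. Both steps depend on a contraction of $S$ with bounded derivatives.

Several ingredients have predecessors. Lipschitz contractibility of spheres is due to Nowak \cite{No} and Benyamini and Sternfeld \cite{BS}; we need a smooth version and give a direct proof. The splitting of $X$ combines the parallel transport map of Terng and Thorbergsson \cite{TT} with Pe\l czy\'nski's decomposition method \cite{Pe}. A shift of coordinates is also the starting point of \cite{Ab}, although the construction there is different. The removal of the double point was suggested by the flexibility of critical points of infinite index \cite{AM1}, and by the fact that an $h$-cobordism becomes trivial after multiplication by a circle \cite{KS}. The proof of the squeezing theorem does not rely on these results. In Section 7 we use the theorem of \cite{ST} to obtain a positive statement that involves no scale.

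\section{Maps with bounded derivatives}

This section fixes the notation and gives uniform versions of two standard facts of symplectic geometry.

\subsection{Notation}

Let $\H=l^2$ be the complex Hilbert space, with real inner product $(u,v)=\Re\langle u,v\rangle$, complex structure $Ju=iu$, and symplectic form $\omega(u,v)=(Ju,v)$. From now on $\B$ and $\Sigma_R$ denote the unit ball and the cylinder in $\H$. Adjoints refer to real inner products. A {\it symplectomorphism} is a diffeomorphism between open sets that preserves $\omega$. A linear symplectomorphism $T$ satisfies
\begin{equation}\label{inverse}
T^{-1}=-JT^*J,\qquad\mbox{hence}\qquad \|T^{-1}\|=\|T\|.
\end{equation}
The Hamiltonian vector field of a function $H$ is defined by $\omega(X_H,\cdot)=dH$.

The letters $X,Y$ stand for real separable Hilbert spaces of infinite dimension. We write points of the complexification $X^\C$ as $q+ip$; then $\omega=-d(p,dq)$. An orthonormal basis of $X$ identifies $X^\C$ with $\H$.

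A $C^\infty$ map $f$ is {\it of class $\BB$} if each derivative $d^kf$, $k\ge1$, is bounded on the domain of $f$. The map itself may be unbounded. This class is closed under sums and compositions, and under continuous multilinear products of bounded maps. A {\it $\BB$-embedding} is a diffeomorphism $f$ onto an open set such that $f$ and $f^{-1}$ are of class $\BB$. The condition on $f^{-1}$ follows from the one on $f$ whenever $(df)^{-1}$ is bounded. By (\ref{inverse}) it is automatic for symplectomorphisms.

If a variable ranges over a unit sphere, we extend the map to the shell $1/2<\|x\|<2$ by radial projection and apply the same definition. Such a map of class $\BB$ is Lipschitz. Finally, $f$ is {\it uniformly injective} if $f(a_n)-f(b_n)\to0$ implies $a_n-b_n\to0$.

\subsection{Tubular neighborhoods}

\begin{lemma}\label{tube}
Let $G(q,y)$, $q\in X$, $y\in Y$, $\|y\|<1$, be a map of class $\BB$ into a Hilbert space. Suppose that the operators $dG(q,0)$ have uniformly bounded inverses and that $q\mapsto G(q,0)$ is uniformly injective. Then for all small $\delta>0$ the restriction of $G$ to $\{\|y\|<\delta\}$ is a $\BB$-embedding. Its image contains a ball about $G(q,0)$ whose radius is independent of $q$.
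\end{lemma}

\proof Let $\|dG(q,0)^{-1}\|\le C$. Since $d^2G$ is bounded, there is $\rho\in(0,1)$ such that $\|dG-dG(q,0)\|\le 1/(2C)$ on the $\rho$-ball about $(q,0)$, for every $q$. On this ball $G$ is injective and $\|(dG)^{-1}\|\le2C$. By the contraction principle, the image of the concentric $\delta$-ball, $\delta\le\rho$, contains the ball of radius $\delta/(2C)$ about $G(q,0)$.

Suppose $G(q,y)=G(q',y')$ with $\|y\|,\|y'\|<\delta<\rho/2$. Then
\[
\|G(q,0)-G(q',0)\|\le2\delta\sup\|dG\|.
\]
If $\delta$ is small, uniform injectivity gives $\|q-q'\|<\rho/2$. So both points lie in one $\rho$-ball and coincide. \qed

We call a map $\iota:X\to\H$ of class $\BB$ a {\it uniform Lagrangian embedding} if
\begin{itemize}
\item[(L1)] $\iota^*\omega=0$;
\item[(L2)] $\|d\iota(q)v\|\ge c\|v\|$ for some $c>0$ and all $q,v$;
\item[(L3)] $\iota$ is uniformly injective;
\item[(L4)] $d\iota(q_0)X+i\,d\iota(q_0)X=\H$ for some $q_0$.
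\end{itemize}
The following is a uniform version of Weinstein's neighborhood theorem \cite{We}.

\begin{prop}\label{weinstein}
Let $\iota$ be a uniform Lagrangian embedding. Then there are $\delta>0$ and a symplectic $\BB$-embedding $\Phi:\{q+ip\in X^\C:\|p\|<\delta\}\to\H$ such that $\|\Phi(q+ip)-\iota(q)\|\le1$.
\end{prop}

\proof For $q,y\in X$, $\|y\|<1$, put
\[
\nu(q,y)=i\,d\iota(q)y,\qquad N(q,y)=\iota(q)+\nu(q,y).
\]
Then $dN(q,0)(v,w)=d\iota\,v+i\,d\iota\,w$. The two terms are orthogonal by (L1), so these operators are uniformly bounded below by (L2). One of them is onto by (L4), hence all are onto by the method of continuity. Thus Lemma \ref{tube} applies to $N$.

By (L1) we have $N^*\omega=d\beta$, where $\beta=\omega(\nu,d\iota)+\frac12\omega(\nu,d\nu)$. Since $\omega(d\iota\,y,d\iota\,w)=0$, the form $\beta$ has no $dy$ component. Explicitly, $\beta=-(P(q,y),dq)$, where
\[
(P(q,y),v)=(d\iota\,y,d\iota\,v)-\tfrac12\,\omega\big(d\iota\,y,\,d^2\iota(y,v)\big).
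\]
Hence $N^*\omega=\Lambda^*\omega$ for the map $\Lambda(q,y)=q+iP(q,y)$ of class $\BB$. We have $\Lambda(q,0)=q$ and $d\Lambda(q,0)(v,w)=v+i\,(d\iota)^*d\iota\,w$. By (L2), Lemma \ref{tube} applies to $\Lambda$ as well.

Restrict $N$ and $\Lambda$ to a set $\{\|y\|<\delta_1\}$ on which both are $\BB$-embeddings and $\|\nu\|\le1$. The image of $\Lambda$ contains a set $\{\|p\|<\delta\}$. On this set take $\Phi=N\circ\Lambda^{-1}$. \qed

\subsection{Hamiltonian extension}

Let $H:[0,1]\times\H\to\R$ be of class $\BB$. Its Hamiltonian vector field is bounded together with all derivatives. So the flow exists globally, and by Gr\"onwall's lemma the time-one map and its inverse are of class $\BB$.

\begin{prop}\label{extension}
Let $\Phi:2r\B\to\H$ be a symplectic $\BB$-embedding. Then there is $H:[0,1]\times\H\to\R$ of class $\BB$, vanishing outside a bounded set, whose time-one map equals $\Phi$ on $r\B$.
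\end{prop}

This is the extension after restriction principle \cite{EH}. We check the bounds in the Appendix.

\subsection{Hilbert scales}

Let $D={\rm Diag}(\theta_1,\theta_2,\ldots)$, where $0<\theta_n\to\infty$. The norms $\|D^sZ\|$ define a Hilbert scale $(\H_s)$, and the norm of an operator $T$ in $\H_s$ is $\|D^sTD^{-s}\|$.

\begin{thm}\label{ST}
{\rm (Sukhov and Tumanov \cite[Theorem 3.1]{ST}.)} Let $\Phi$ be a $C^1$ symplectomorphism of $r\B$ onto an open subset of $\Sigma_R$. Suppose that for some Hilbert scale and some $s_0>0$ the operators $d\Phi(Z)$ and $d\Phi(Z)^{-1}$ are bounded in $\H_s$ uniformly in $Z\in r\B$ and $s\in[0,s_0]$. Then $r\le R$.
\end{thm}

\section{Main results}

\begin{thm}\label{main}
{\rm (Squeezing theorem.)} Let $0<R<r$. There is a Hamiltonian $H:[0,1]\times\H\to\R$ of class $\BB$, vanishing outside a bounded set, whose time-one map $\varphi$ satisfies
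\[
\varphi(r\B)\subset R\B\subset\Sigma_R.
\]
In particular, $\varphi$ is a symplectomorphism of $\H$ equal to the identity outside a bounded set, and every derivative of $\varphi$ and of $\varphi^{-1}$ is bounded on $\H$.
\end{thm}

This answers the question of \cite{Ab}. It also shows that Theorem \ref{ST} is false for $s_0=0$, whatever bounds on higher derivatives are added, and that convexity cannot be dropped in \cite{AM2}.

We derive Theorem \ref{main} from a statement about the unbounded domain
\[
\Pi=\{q+ip\in\H:\|p\|<1\}.
\]

\begin{thm}\label{slab}
There exists a symplectic $\BB$-embedding $\Phi:\Pi\to\B$.
\end{thm}

\noindent{\bf Proof of Theorem \ref{main}.} For $r\ge R$ put $\mu=r/R$ and
\begin{equation}\label{rescale}
\Phi_{r,R}(q+ip)=R\,\Phi\big(R^{-1}(\mu q+i\mu^{-1}p)\big).
\end{equation}
This is a symplectic $\BB$-embedding of $r\B$ in $R\B$. Apply Proposition \ref{extension} to $\Phi_{2r,R}$. \qed

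\begin{cor}\label{cor}
\begin{itemize}
\item[(i)] There is an absolute constant $C$ such that for all $r\ge R$ some symplectic $\BB$-embedding $r\B\to R\B$ has differential bounded by $Cr/R$.
\item[(ii)] Every $C^1$ symplectomorphism $\Psi$ of $r\B$ onto an open subset of $\Sigma_R$ satisfies $\sup\|d\Psi\|\ge r/R$. Thus {\rm (i)} is sharp up to the value of $C$.
\item[(iii)] The whole space $\H$ is symplectomorphic to an open subset of $\B$ by a map all of whose derivatives are bounded on bounded sets.
\item[(iv)] Every bounded set is displaced from itself by the time-one maps of Hamiltonians of class $\BB$ with bounded support and arbitrarily small sup-norm.
\end{itemize}
\end{cor}

\proof Part (i) follows from (\ref{rescale}).

(ii) Let $M=\sup\|d\Psi\|<\infty$. By (\ref{inverse}), $\|d\Psi^{-1}\|\le M$. Follow a ray from $\Psi(0)$ at unit speed. As long as it stays in the image, its preimage moves at speed at most $M$. If it first left the image at a time less than $r/M$, the preimage would converge to a point of $r\B$. The exit point would then belong to the image, a contradiction. So the image contains a ball of radius $r/M$, and $r/M\le R$.

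(iii) Let $\psi(p)=p(1+\|p\|^2)^{-1/2}$. The map $q+ip\mapsto(d\psi(p)^*)^{-1}q+i\psi(p)$ preserves $(q,dp)$. It is a symplectomorphism of $\H$ onto $\Pi$ whose derivatives are bounded on bounded sets. Compose it with $\Phi$.

(iv) Cutting off a linear function, we get a Hamiltonian $K$ of class $\BB$ with bounded support that displaces $\B$. Then $R^2K(\varphi(Z)/R)$, with $\varphi$ from Theorem \ref{main}, displaces $r\B$. Let $R\to0$. \qed

We do not know the best constant in (i), and we do not claim the bound (i) for the global map $\varphi$.

The next result shows what separates Theorem \ref{main} from Theorem \ref{ST}. We call $\Psi$ {\it weakly continuous} if $Z_n\wto Z$ in its domain implies $\Psi(Z_n)\wto\Psi(Z)$.

\begin{thm}\label{weak}
Let $\Psi$ be a weakly continuous symplectomorphism of $r\B$ onto an open subset of $\Sigma_R$, with uniformly continuous differential. Then $r\le R$.
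\end{thm}

We deduce this from Theorem \ref{ST} in Section 7. By Theorem \ref{main}, weak continuity cannot be omitted.

\section{The unit sphere of a Hilbert space}

In this section $S$ is the unit sphere of $X=l^2(\R)$, and $e=e_1$ is the first basis vector.

\subsection{A quadratic contraction}

\begin{lemma}\label{contraction}
There is a map $h:\R\times S\to S$ of class $\BB$ such that $h(t,x)=x$ for $t\le0$ and $h(t,x)=e$ for $t\ge1$.
\end{lemma}

\proof Consider the continuous quadratic map
\[
\kappa(x)=\sum_{j,k\ge1}x_jx_k\,e_{2^j3^k}.
\]
We have $\|\kappa(x)\|=\|x\|^2$ and $\kappa(x)\perp e$. Let $P_n$ be the projection onto the first $n$ coordinates, with $P_0=0$. Since $2^j3^k>\max(j,k)$,
\[
\|P_n\kappa(x)\|\le\|P_{n-1}x\|^2.
\]
Given $x\in S$, take the first $n$ with $\|P_nx\|\ge1/2$. Then $\|P_n\kappa(x)\|\le1/4$, so $\|x+\kappa(x)\|\ge1/4$.

The point of a chord of $S$ nearest to the origin is its midpoint. Therefore the segments $[x,\kappa(x)]$ and $[\kappa(x),e]$ stay at distance at least $1/8$ from the origin. Traverse them in turn for $0\le t\le 1$, using a fixed smooth parametrization that is stationary near the three vertices, and divide by the norm. \qed

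\begin{cor}\label{nofixed}
There is $T:X\to X$ of class $\BB$ with bounded support such that $\|T(x)\|\le4$ and $\|x-T(x)\|\ge1$ for all $x$.
\end{cor}

\proof Take a smooth nondecreasing function $\rho$ with $\rho(t)=1$ for $t\le1$ and $\rho(t)=t$ for $t\ge2$. Put $V(x)=\rho(\|x\|)\,h(2-\|x\|,x/\|x\|)$ and $V(0)=e$. Then $V=e$ for $\|x\|\le1$, $V(x)=x$ for $\|x\|\ge2$, and $\|V\|\ge1$ everywhere. Take $T(x)=x-V(x)$. \qed

\subsection{Splitting off a sphere}

\begin{prop}\label{split}
There is a diffeomorphism $\Psi:X\to S\times X$ such that $\Psi$ and $\Psi^{-1}$ are of class $\BB$.
\end{prop}

\proof {\it Step 1: a group of paths.} Let $\mathfrak g$ be the Hilbert space of skew-symmetric Hilbert--Schmidt operators on $X$, and let $\PP=L^2([0,1],\mathfrak g)$. For $u\in\PP$ let $U_u(t)$ be the orthogonal operator defined by $U_u'=uU_u$, $U_u(0)=I$. The path $U_u$ determines $u$. Put
\[
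u*v=u+U_uvU_u^{-1},\qquad v^{-1}=-U_v^{-1}vU_v .
\]
Differentiation gives $U_{u*v}=U_uU_v$. So $(\PP,*)$ is a group with unit $0$. Note that $\|v^{-1}\|=\|v\|$ and $\|u*v\|\le\|u\|+\|v\|$.

The $k$-th term of the series
\[
U_w(t)=\sum_{k\ge0}\ \int_{t>t_1>\dots>t_k>0}w(t_1)\cdots w(t_k)\,dt_1\cdots dt_k
\]
has operator norm at most $\|w\|^k/k!$. Furthermore, $U_{u+w}=U_uU_{\tilde w}$, where $w\mapsto\tilde w=U_u^{-1}wU_u$ is a linear isometry of $\PP$. Thus the map $u\mapsto U_u$, with values in the space of continuous paths of bounded operators, has at every point a power series with the same majorant $e^{\|w\|}$. Hence it is bounded and of class $\BB$, and so is $u\mapsto U_u^{-1}=U_u^*$. It follows that $u*v$ and $v^{-1}$ are of class $\BB$ when $v$ ranges over a ball and $u$ over all of $\PP$.

{\it Step 2: a projection onto $S$ and a section.} Define $F:\PP\to S$ by $F(u)=U_u(1)^{-1}e$. This map is of class $\BB$, and
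\[
F(0)=e,\qquad F(u*v)=U_v(1)^{-1}F(u).
\]
For $x\in S$ write $h=h(t,x)$ for the path of Lemma \ref{contraction}, and $\dot h=\partial_th$. Define $\sigma(x)\in\PP$ by
\[
\sigma(x)(t)\,y=(h,y)\dot h-(\dot h,y)h.
\]
The map $\sigma:S\to\PP$ is bounded and of class $\BB$. Since $\sigma(x)h=\dot h$, we have $U_{\sigma(x)}(t)x=h(t,x)$, and so $U_{\sigma(x)}(1)x=e$. Therefore the map
\[
\Theta:\PP\times S\to\PP,\qquad\Theta(u,x)=u*\big(\sigma(F(u))^{-1}*\sigma(x)\big),
\]
is of class $\BB$ and satisfies
\begin{equation}\label{replace}
F(\Theta(u,x))=x,\qquad\Theta(u,F(u))=u,\qquad\Theta(\Theta(u,x),x')=\Theta(u,x').
\end{equation}
In other words, $\Theta(u,x)$ is obtained from $u$ by replacing its spherical coordinate $F(u)$ with $x$.

{\it Step 3: the shift.} Let $l^2(\PP)$ be the Hilbert sum of countably many copies of $\PP$; it is isometric to $X$. Define $\Psi:l^2(\PP)\to S\times l^2(\PP)$ and $\tilde\Psi:S\times l^2(\PP)\to l^2(\PP)$ by
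\begin{align*}
\Psi(u_1,u_2,\ldots)&=\big(F(u_1);\ \Theta(u_1,F(u_2)),\ \Theta(u_2,F(u_3)),\ldots\big),\\
\tilde\Psi(x;u_1,u_2,\ldots)&=\big(\Theta(u_1,x),\ \Theta(u_2,F(u_1)),\ \Theta(u_3,F(u_2)),\ldots\big).
\end{align*}
The map $(u,u')\mapsto\Theta(u,F(u'))$ is of class $\BB$ and vanishes at $(0,0)$. Hence both sequences are square summable. Apply Taylor's formula to each term and use
\[
\sum_j\|w^1_j\|^2\cdots\|w^k_j\|^2\le\prod_{m=1}^k\sum_j\|w_j^m\|^2.
\]
This shows that $\Psi$ and $\tilde\Psi$ are smooth and of class $\BB$. By (\ref{replace}) they are inverse to each other. \qed

\section{Removing a saddle point}

Let $Y=X\times X$, with points $\xi=(x,y)$, and let $Q(x,y)=(x,-y)$. Regard $\frac12(Q\xi,\xi)$ as a function of $(\xi,t)\in Y\times\R$. Its critical set is the $t$-axis. We remove this set by a perturbation supported near it. Below, $\nabla$ is the gradient in $\xi$.

\begin{prop}\label{saddle}
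For every $\varepsilon>0$ there is a function $g:Y\times\R\to\R$ of class $\BB$ such that $g=0$ for $\|\xi\|\ge\varepsilon$, $\|\nabla g\|\le\varepsilon$ everywhere, and
\begin{equation}\label{nocrit}
\inf_{\xi,t}\big(\|Q\xi+\nabla g\|+|g_t|\big)>0.
\end{equation}
\end{prop}

\proof We construct $f(\xi,t)$ such that $f_0=f-(Q\xi,\xi)$ is of class $\BB$ and vanishes for large $\|\xi\|$, and such that $\inf(\|\nabla f\|+|f_t|)>0$. Then $g=\frac12\lambda^2f_0(\xi/\lambda,t)$ has the required properties for small $\lambda>0$.

{\it Step 1: two functions with no common zero.} Take $T$ from Corollary \ref{nofixed}. Let $T_1:X\to X$ be of class $\BB$ with bounded support, with $T_1(x)=x$ for $\|x\|\le5$. Put $C_0=5+\sup\|T_1\|$. Choose $\zeta:X\to[0,1]$ of class $\BB$ with bounded support, such that $\zeta(x)=1$ for $\|x\|\le C_0$ and $\|d\zeta\|\le1/(2C_0)$. Set
\[
\hat x=x-\zeta(x)T(y),\qquad \hat y=y-\zeta(y)T_1(x),\qquad a=\|\hat y\|^2,\qquad b=\|\hat x\|^2.
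\]
Outside a bounded subset of $Y$ we have $\hat x=x$ and $\hat y=y$.

If $a,b\le1$, then $\|x\|\le5$ and $\|y\|\le C_0$. In this case $\hat x+\hat y=y-T(y)$, which has norm at least $1$. Consequently
\begin{equation}\label{ab}
\max(a,b)\ge1/4\quad\mbox{on }Y.
\end{equation}
The derivative of $b$ along the vector $(\hat x,0)$ equals $2\big(\hat x,\hat x-(d\zeta(x)\hat x)\,T(y)\big)\ge\|\hat x\|^2$. The same computation applies to $a$ along $(0,\hat y)$. Hence
\begin{equation}\label{grad}
\|\nabla a\|\ge\sqrt a,\qquad\|\nabla b\|\ge\sqrt b.
\end{equation}

{\it Step 2: a periodic function of $t$.} In this step $a,b\ge0$ are independent variables. Let $\alpha(a)=a/(1+a)$. Let $m$ be smooth and nondecreasing, equal to $0$ on $[0,1/8]$ and to $1$ on $[1/4,\infty)$. Let $\phi$ be smooth and nondecreasing on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Put
\begin{gather*}
w_0=-\alpha(a),\qquad w_1=-\alpha(a)-6m(a),\qquad w_2=\alpha(b)+6m(b)-6,\\
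w_3=\alpha(b)-6,\qquad w_4=-\alpha(a)-4.
\end{gather*}
For $j\le t\le j+1$, $j=0,1,2,3$, define
\[
k(a,b,t)=t+(1-\phi(t-j))\,w_j+\phi(t-j)\,w_{j+1}.
\]
Since $w_4=w_0-4$, the function $k$ extends to a smooth bounded function of period $4$ in $t$. Everywhere $k_a\le0\le k_b$. We claim that, when $\max(a,b)\ge1/4$, at least one of the following holds:
\begin{itemize}
\item[(A)] $k_t\ge1$;
\item[(B)] $a\ge1/8$, $k_b=0$ and $k_a\le-\alpha'(a)$;
\item[(C)] $b\ge1/8$, $k_a=0$ and $k_b\ge\alpha'(b)$.
\end{itemize}
Indeed, $k_t=1+\phi'(t-j)(w_{j+1}-w_j)$. We have
\[
w_2-w_1\ge6(m(a)+m(b)-1)\ge0,\qquad w_4-w_3=2-\alpha(a)-\alpha(b)\ge0,
\]
so (A) holds for $j=1$ and $j=3$. For $j=0$ we have (A) if $a\le1/8$ and (B) otherwise. For $j=2$ we have (A) if $b\le1/8$ and (C) otherwise.

{\it Step 3: gluing.} Substitute the functions of Step 1 for $a,b$, and put $n=a+b$. Choose $M>1$ such that $\hat x=x$ and $\hat y=y$ wherever $n>M-1$. Let $\eta_1$ be smooth and nondecreasing, equal to $0$ for $n\le M$ and to $1$ for $n\ge M+1$. Let $\eta_2\ge0$ be smooth, equal to $1$ for $n\le M+1$ and to $0$ for large $n$, with $|\eta_2'|\sup|k|\le1/2$. Define
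\[
f=\eta_1(n)(b-a)+\eta_2(n)\,k(a,b,t).
\]
For large $\|\xi\|$ we have $f=\|x\|^2-\|y\|^2$, and $f_0$ is of class $\BB$. It remains to bound the derivative of $f$ from below. By (\ref{ab}), one of (A), (B), (C) holds at every point.

If $n\le M+1$ and (A) holds, then $f_t\ge1$.

If $n\le M$ and (B) or (C) holds, then $\nabla f$ equals $k_a\nabla a$ or $k_b\nabla b$, respectively. By (\ref{grad}), $\|\nabla f\|\ge\alpha'(M)/\sqrt8$.

If $n\ge M$, then $a=\|y\|^2$, $b=\|x\|^2$, $\|Q\xi\|=\sqrt n$, and
\[
(\nabla f,Q\xi)=2\eta_1n+2\eta_1'(b-a)^2+2\eta_2(bk_b-ak_a)+2\eta_2'(b-a)k.
\]
The first three terms are nonnegative. For $n\le M+1$ the last term vanishes, and in cases (B) and (C) the third is at least $\alpha'(M+1)/4$. For $n\ge M+1$ the first term is $2n$ and the last is at least $-n$, so $\|\nabla f\|\ge\sqrt n$. This covers all points. \qed

\section{Proof of Theorem \ref{slab}}

\subsection{A Whitney sphere without double points}

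Now let $S=\{(\xi,s)\in Y\times\R:\|\xi\|^2+s^2=1\}$. Choose a smooth function $\vartheta$ with $\vartheta(s)=0$ for $s\le-1/2$, $\vartheta(s)=\pi/2$ for $s\ge1/2$, and $\vartheta'>0$ in between. Define
\[
\ell_0:S\times\R\to Y^\C\times\C,\qquad\ell_0(\xi,s,t)=(e^{i\vartheta(s)}\xi,\ t).
\]
This map identifies the two poles $\xi=0$, $s=\pm1$. We modify it near the upper pole.

Take $g$ from Proposition \ref{saddle} with $\varepsilon=1/10$. Put
\[
S_+=S\cap\{s>1/2\},\qquad K=S_+\cap\{\|\xi\|<\varepsilon\}.
\]
Define $\ell=\ell_0$ outside $S_+\times\R$, and on $S_+\times\R$ define
\begin{equation}\label{sheet}
\ell(\xi,s,t)=\big(-\nabla g+i(\xi+Q\nabla g),\ t+ig_t\big).
\end{equation}
Then $\ell=\ell_0$ outside $K\times\R$, and $\ell$ is of class $\BB$. Its first component is bounded, and so is the imaginary part of its second component.

\begin{lemma}\label{whitney}
The map $\ell$ satisfies {\rm (L1)--(L4)}, with the tangent spaces of $S\times\R$ in place of $X$.
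\end{lemma}

\proof The map (\ref{sheet}) is the composition of the graph map $(\xi,t)\mapsto(\xi+i\nabla g,\,t+ig_t)$ with the linear symplectomorphism
\[
(q+ip,\tau)\mapsto\big(i(q+Qp+ip),\tau\big).
\]
Also $(\xi,t)$ are bi-Lipschitz coordinates on $S_+\times\R$. Hence the restriction of $\ell$ to $S_+\times\R$ satisfies (L1), (L2) and (L3).

The pull-back of the primitive $\frac12\omega(Z,dZ)$ by $\ell_0$ is the closed form $\frac12(1-s^2)\vartheta'(s)\,ds$. This completes (L1).

A tangent vector $(v,\dot s,\dot t)$ satisfies $(\xi,v)+s\dot s=0$, and its image under $d\ell_0$ has squared norm
\[
\|v\|^2+\vartheta'(s)^2\|\xi\|^2\dot s^2+\dot t^2.
\]
For $|s|\ge1/4$ we have $|\dot s|\le4\|v\|$. For $|s|\le1/4$ the coefficient $\vartheta'(s)\|\xi\|$ is bounded below. This completes (L2).

At the lower pole the image of $d\ell$ is the real subspace $Y\times\R$, which gives (L4).

To prove (L3), suppose $\ell(z_n,t_n)-\ell(z_n',t_n')\to0$, where $z_n=(\xi_n,s_n)$ and $z'_n=(\xi'_n,s'_n)$. Clearly $t_n-t_n'\to0$. It suffices to show that $z_n-z_n'\to0$ along a subsequence of any given subsequence. Up to symmetry, we may therefore assume that one of the following cases holds for all $n$.

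{\it Case 1: $z_n,z_n'\in S_+$.} This was settled above.

{\it Case 2: $z_n,z_n'\notin K$.} Here $\ell=\ell_0$. With $c_n=\cos(\vartheta(s_n)-\vartheta(s_n'))\in[0,1]$,
\begin{equation}\label{distance}
\|e^{i\vartheta(s_n)}\xi_n-e^{i\vartheta(s_n')}\xi_n'\|^2=c_n\|\xi_n-\xi_n'\|^2+(1-c_n)(\|\xi_n\|^2+\|\xi_n'\|^2).
\end{equation}
The right side is at least $\frac12\|\xi_n-\xi_n'\|^2$, so $\xi_n-\xi_n'\to0$. We may assume that $s_n\to s$ and $s_n'\to s'$; then $s'=\pm s$. Suppose $s'\ne s$. Then $\vartheta(s)\ne\vartheta(s')$, and (\ref{distance}) forces $\xi_n,\xi_n'\to0$. So one of the two sequences tends to the upper pole, which is impossible outside $K$. Hence $s'=s$.

{\it Case 3: $z_n\in K$, $z_n'\notin S_+$.} The first component of $\ell(z_n,t_n)$ has norm at most $3\varepsilon$. So $\|\xi_n'\|<1/2$ for large $n$. Then $s_n'<-1/2$, and $\ell(z_n',t_n')$ is real. But $\|\xi+Q\nabla g\|=\|Q\xi+\nabla g\|$, so by (\ref{nocrit}) the imaginary part of $\ell(z_n,t_n)$ is bounded away from zero. This case cannot occur. \qed

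Write $X=\R\times X'$. Proposition \ref{split} gives a bi-Lipschitz diffeomorphism $\Psi:X\to S\times\R\times X'$ of class $\BB$. By Lemma \ref{whitney},
\[
\iota=(\ell\times{\rm id}_{X'})\circ\Psi:X\to Y^\C\times X^\C
\]
is a uniform Lagrangian embedding. Proposition \ref{weinstein} now gives $\delta_0,C_1>0$ and a symplectic $\BB$-embedding
\begin{equation}\label{first}
\Phi_1:\{q+ip\in X^\C:\|p\|<\delta_0\}\to\{(z,w)\in Y^\C\times X^\C:\|z\|<C_1,\ \|\Im w\|<C_1\}.
\end{equation}

\subsection{Folding the remaining directions}

Only $\Re w$ is unbounded in (\ref{first}). We deal with it by means of the Gaussian embedding of a Hilbert space in a sphere, which goes back to Schoenberg \cite{Sc}.

\begin{lemma}\label{fold}
For some $\delta>0$ there is a $\BB$-embedding $\Gamma$ of $\{(y,q)\in Y\times X:\|y\|<\delta\}$ onto a bounded open subset of $Y\times X$.
\end{lemma}

\proof Let $\gamma_1,\gamma_2,\ldots$ be independent standard Gaussian variables on a standard probability space. Identify $Y$ with the complex $L^2$ space of this measure, regarded as a real Hilbert space. For $q\in X$ put $W(q)=\sum q_j\gamma_j$ and $E(q)=e^{iW(q)}\in Y$.

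We have $\|W(v)\|_{L^p}=c_p\|v\|$ for $p<\infty$, with $c_2=1$. By Taylor's formula and H\"older's inequality, $E$ is of class $\BB$, with
\[
d^kE(q)(v_1,\ldots,v_k)=i^kW(v_1)\cdots W(v_k)E(q).
\]
In particular, $dE(q)$ is an isometric embedding. Moreover $\|E(q)\|=1$ and
\[
\|E(q)-E(q')\|^2=2-2e^{-\|q-q'\|^2/2},
\]
so $E$ is uniformly injective.

For $\|y\|<1$ define $\Gamma(y,q)=(E(q)+y,\ dE(q)^*y)$. This map is bounded and of class $\BB$. Its differential at $(0,q)$ is
\[
(w,v)\mapsto(w+dE\,v,\ dE^*w)=(w',v').
\]
The inverse is given by $v=dE^*w'-v'$ and $w=w'-dE\,v$, and is uniformly bounded. Apply Lemma \ref{tube}. \qed

Compose $\Phi_1$ with the linear symplectomorphism $q+ip\mapsto\mu q+i\mu^{-1}p$ of $(Y\times X)^\C$, where $\mu=\delta/C_1$. The real part of the resulting map takes values in the domain of $\Gamma$, and its imaginary part is bounded. Next compose with the cotangent lift
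\[
q+ip\mapsto\Gamma(q)+i\,(d\Gamma(q)^*)^{-1}p,\qquad q,p\in Y\times X.
\]
The lift is a symplectomorphism onto an open set. Where $p$ is bounded, it is bounded and of class $\BB$.

We obtain a symplectic $\BB$-embedding $\Phi_2$ of $\{\|p\|<\delta_0\}$ in some ball $\rho\B$. The map $\rho^{-1}\Phi_2(\rho Z)$ embeds $\{\|p\|<\delta_0/\rho\}$ in $\B$, and this slab is linearly symplectomorphic to $\Pi$. Theorem \ref{slab} is proved. \qed

\section{Application to weakly continuous maps}

Weak limits have been used to prove non-squeezing for particular equations, for instance in \cite{KVZ}. Here we show that, for maps with uniformly continuous differential, weak continuity is the intrinsic form of the hypothesis of Theorem \ref{ST}. Theorem \ref{weak} follows from part (ii) below and Theorem \ref{ST} by letting $r'\to r$.

\begin{prop}
Let $\Psi$ be a $C^1$ symplectomorphism defined on $r\B$.
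\begin{itemize}
\item[(i)] If $\Psi$ satisfies the scale hypothesis of Theorem \ref{ST}, then it is weakly continuous.
\item[(ii)] If $\Psi$ is weakly continuous and $d\Psi$ is uniformly continuous, then for every $r'<r$ the restriction of $\Psi$ to $r'\B$ satisfies that hypothesis for a suitable scale.
\end{itemize}
\end{prop}

\proof (i) Put $s=s_0$. By (\ref{inverse}),
\[
\|D^{-s}\,d\Psi\,D^s\|=\|D^s(d\Psi)^{-1}D^{-s}\|\le C.
\]
So $\Psi$ is Lipschitz for the norm $\|D^{-s}Z\|$. Since $D^{-s}$ is compact and injective, this norm induces the weak topology on bounded sets. The image of $\Psi$ is bounded, and (i) follows.

(ii) Uniform continuity on a ball implies that $d\Psi$ is bounded. By (\ref{inverse}), the family $\FF=\{d\Psi(Z)^{\pm1}:\|Z\|\le r'\}$ is bounded.

Let $\|Z_n\|\le r'$, $Z_n\wto Z$ and $v_n\wto v$. For each small $\tau>0$ the quotients $\tau^{-1}(\Psi(Z_n+\tau v_n)-\Psi(Z_n))$ converge weakly to the same quotient for $(Z,v)$. As $\tau\to0$ they tend to $d\Psi(Z_n)v_n$ in norm, uniformly in $n$. Hence $d\Psi(Z_n)v_n\wto d\Psi(Z)v$.

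It follows that $T_nv_n\wto0$ whenever $T_n\in\FF$ and $v_n\wto0$. Indeed, passing to subsequences we may assume that $T_n=d\Psi(Z_n)^{\pm1}$ with a fixed sign, $Z_n\wto Z$ and $T_nv_n\wto w$. For the plus sign $w=0$ directly. For the minus sign we get $d\Psi(Z)w=0$, so again $w=0$.

Let $P_n$ be the projection of $\H$ onto the first $n$ coordinates. By the preceding paragraph, $\sup_{T\in\FF}\|P_mT(I-P_n)\|\to0$ as $n\to\infty$, for each $m$. By (\ref{inverse}) the same holds for $(I-P_n)TP_m$. Choose $0=n_0<n_1<\cdots$ so that for all $T\in\FF$
\[
\|P_{n_j}T(I-P_{n_{j+1}})\|\le4^{-j},\qquad\|(I-P_{n_{j+1}})TP_{n_j}\|\le4^{-j}.
\]
Put $\Delta_j=P_{n_j}-P_{n_{j-1}}$ and $D=\sum_{j\ge1}2^j\Delta_j$. Then $\|\Delta_jT\Delta_k\|\le4^{2-\max(j,k)}$ for $|j-k|\ge2$. For $0\le s\le1$ write
\[
D^sTD^{-s}=\sum_{j,k}2^{s(j-k)}\Delta_jT\Delta_k .
\]
Each of the three central block diagonals has norm at most $2\|T\|$. The remaining terms contribute at most $2\sum_{k}\sum_{1\le j\le k-2}2^{k-j}4^{2-k}<\infty$. Thus the hypothesis holds with $s_0=1$. \qed

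\section{Appendix: Proof of Proposition \ref{extension}}

Let $L=d\Phi(0)$. In the polar decomposition $L=Ue^A$, the symmetric operator $A=\frac12\log(L^*L)$ anticommutes with $J$ by (\ref{inverse}). So $e^{tA}$ is symplectic and $U$ is unitary. Write $U=e^{iB}$ with $B$ bounded, complex linear and self-adjoint. Then $L_t=e^{itB}e^{tA}$ is a smooth path of linear symplectomorphisms from $I$ to $L$.

For $t\in[0,1]$ and $Z\in2r\B$ put
\[
\Phi_t(Z)=t\Phi(0)+L_tL^{-1}\int_0^1d\Phi(\tau tZ)Z\,d\tau.
\]
The integral equals $t^{-1}(\Phi(tZ)-\Phi(0))$ for $t>0$, and $LZ$ for $t=0$. So each $\Phi_t$ is a symplectomorphism onto an open set, with $\Phi_0={\rm id}$ and $\Phi_1=\Phi$. The map $(t,Z)\mapsto\Phi_t(Z)$ is bounded and of class $\BB$.

Since $\Phi_t^*\omega$ does not depend on $t$, the form $\beta_t=\omega(\partial_t\Phi_t,d\Phi_t\,\cdot)$ is closed. Its primitive $K_t(Z)=\int_0^1\beta_t(\tau Z)Z\,d\tau$ is bounded and of class $\BB$ in $(t,Z)$. Take a cut-off function $\chi$ of class $\BB$, equal to $1$ on $r\B$ and to $0$ outside $\frac32r\B$. Define
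\[
H_t=(\chi K_t)\circ\Phi_t^{-1}\quad\mbox{on }\Phi_t(2r\B),\qquad H_t=0\quad\mbox{elsewhere}.
\]
The map $(t,Z)\mapsto(t,\Phi_t(Z))$ is injective and its differential has a uniformly bounded inverse. So $H$ is of class $\BB$ on the image of this map, which is open in $[0,1]\times\H$.

As in the proof of Lemma \ref{tube}, there is $\delta>0$ such that $\Phi_t(2r\B)$ contains the $\delta$-neighborhood of $\Phi_t(\frac32r\B)$ for all $t$. Hence a point $W\notin\Phi_t(2r\B)$ is at distance at least $\delta/2$ from $\Phi_{t'}(\frac32r\B)$ for all $t'$ near $t$. So $H$ vanishes near $(t,W)$. Thus $H$ is of class $\BB$ on $[0,1]\times\H$, and it vanishes outside a bounded set.

On $\Phi_t(r\B)$ the Hamiltonian vector field of $H_t$ is $\partial_t\Phi_t\circ\Phi_t^{-1}$. Therefore the flow of $H$ coincides with $\Phi_t$ on $r\B$. \qed

\end{document}
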